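# The exact $L^p$ norm of the Bergman projection for large $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** C. Liu conjectured that the Bergman projection of the unit disk has norm $\Gamma(2/p)\Gamma(2/q)$ on $L^p$, where $1/p+1/q=1$. We prove this for all sufficiently large $p$ and, by duality, for all $p$ sufficiently close to $1$. The same formula holds on the half-plane.

## 1. Introduction

Let $\mathbb D$ be the unit disk and $\mathbb H=\{z=x+iy:x>0\}$. With $dA$ denoting area measure, the Bergman projections are

$$P_{\mathbb D}f(z)=\frac1\pi\int_{\mathbb D}\frac{f(w)\,dA(w)}{(1-z\bar w)^2},\qquad P_{\mathbb H}f(z)=\frac1\pi\int_{\mathbb H}\frac{f(w)\,dA(w)}{(z+\bar w)^2}.$$

For $1<p<\infty$ they project $L^p$ boundedly onto the space $A^p$ of holomorphic $L^p$ functions. Throughout, $1/p+1/q=1$.

### Previous results

Dostanić and Zhu [3] computed the $L^p$ norm of the positive operator whose kernel is the modulus of the Fock kernel. The norm of a holomorphic projection itself is harder to find, because it depends on cancellation. It is known for two of the three classical projections. Hollenbeck and Verbitsky [7] treated the Riesz projection, and Gryc and Kemp [5] treated the Fock projection using Lieb's theorem on Gaussian kernels.

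For the Bergman projection, Zhu [10] found the order of growth in $p$. Dostanić [2] gave explicit bounds and conjectured the value $\csc(\pi/p)$. Liu [8] disproved that conjecture. The best bounds I know of for large $p$ are

$$\Gamma(2/p)\Gamma(2/q)\le\|P_{\mathbb D}\|_{L^p\to L^p}\le\frac{\pi}{\sin(\pi/p)}\qquad(1<p<\infty);\tag{1}$$

see [8] and [9, Theorem 1.1]. Liu conjectured that the lower bound is the norm.

On the half-plane, $P_{\mathbb H}$ is a restriction of the Beurling–Ahlfors transform, up to a reflection and a sign. So the recent proof of Iwaniec's conjecture [1] gives $\|P_{\mathbb H}\|_{L^p\to L^p}\le\max(p,q)-1$.

As $p\to\infty$, both upper bounds are asymptotically twice the conjectured value. To my knowledge, the norm was not known for any $p\ne2$.

### The result

**Theorem 1.** *There is an absolute constant $p_0$ such that, whenever $\max(p,q)\ge p_0$,*

$$\|P_{\mathbb D}\|_{L^p\to L^p}=\|P_{\mathbb H}\|_{L^p\to L^p}=\Gamma(2/p)\Gamma(2/q).$$

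*Neither norm is attained.*

By the Hahn–Banach theorem, this is also the best constant in the duality inequality $\|F\|_{A^p}\le C\|F\|_{(A^q)^*}$.

I have not computed $p_0$. Liu's conjecture remains open for $2<\max(p,q)<p_0$.

### Method

The model extremals on $\mathbb H$ are $F=z^{-2/p}$ and $G=z^{-2/q}$, which just fail to lie in $A^p$ and $A^q$. Given any $F\in A^p$, we construct a weight $\sigma$ and an angle $\theta$ that play the roles of $|z|^{-2}$ and $\arg z$. From them we build a holomorphic test function $G$.

The terms that are linear in the deviation from the model cancel exactly. For large $p$, the quadratic errors are smaller than explicit positive remainders, so there is no loss in the constant.

Passing from $L^p$ to weighted $L^2$ is in the spirit of Rubio de Francia. Comparison with a positive harmonic function was suggested by Hedenmalm's work on $P_{\mathbb D}L^\infty$ [6]. Lemma 4 is a Bochner argument of Cheng–Yau type, and Section 9 begins with de Leeuw's transference argument. Apart from the lower bound in (1), we use only textbook facts.

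## 2. Notation and reduction

Put

$$a=\frac2p,\qquad \beta=1-a,\qquad C=\Gamma(a)\Gamma(2-a)=\frac{\pi\beta}{\sin\pi a},\qquad\gamma=aC=1+O(a).$$

We always assume that $a$ is sufficiently small. **All constants in $O(\cdot)$ and $\lesssim$ are absolute.** In particular, they do not depend on $p$ or $F$. The letter $K$ denotes such a constant.

Unspecified integrals are over $\mathbb H$ with respect to $dA$. We write $\langle f,g\rangle=\int f\bar g$, and $\|f\|_w^2=\int|f|^2w$ for a weight $w$.

**Proposition 2.** *If $a$ is sufficiently small, then for every nonzero $F\in A^p(\mathbb H)$ there is $G\in A^q(\mathbb H)$ with*

$$C\operatorname{Re}\langle G,F\rangle-\frac1q\int|G|^q>\frac1p\int|F|^p .$$

If $F=P_{\mathbb H}f$, then $\langle G,F\rangle=\langle G,f\rangle$. Young's inequality and Proposition 2 therefore give

$$\|P_{\mathbb H}f\|_{L^p}<C\|f\|_{L^p}\qquad(f\neq0).\tag{2}$$

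Sections 3–8 prove Proposition 2. We use the operators

$$X=x\partial_x,\qquad Y=x\partial_y,\qquad D=X-iY=2x\partial_z,\qquad\bar D=X+iY .$$

They satisfy

$$\bar DD=x^2\Delta+D,\qquad \bar DD-D\bar D=D-\bar D,\qquad XY=YX+Y.$$

We will repeatedly use the following *divergence principle*. If $u_1,u_2\in L^1$ and the distribution $(D+1)u_1+(\bar D+1)u_2$ lies in $L^1$, then its integral is zero. Indeed, it equals $2\partial_z(xu_1)+2\partial_{\bar z}(xu_2)$. Cutting off the hyperbolic distance gives compactly supported $\chi_j\uparrow1$ with $\sup x|\nabla\chi_j|\to0$, and we test against these.

## 3. Some functions of an angle

In this section $\theta$ is a variable in $I=[-\pi/2,\pi/2]$, and $O(\cdot)$ refers to every fixed $C^j(I)$ norm. Write

$$\zeta=e^{-2i\theta},\qquad\zeta^s=e^{-2is\theta},\qquad Q=|1+\zeta|^2=4\cos^2\theta,$$

and define

$$\mathcal TU=(1-\bar\zeta)U-\frac{1+\bar\zeta}{2i}U'=-\frac{(QU)'}{2i(1+\zeta)} .$$

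If $f\in C^\infty(I)$ and $\int_I(1+\zeta)f\,d\theta=0$, then $\mathcal TU=f$ has the solution

$$U=-\frac{2i}{Q}\int_{-\pi/2}^\theta(1+\zeta)f .$$

The integral vanishes to second order at both endpoints. Hence $U\in C^\infty(I)$, and $f\mapsto U$ is continuous in $C^\infty(I)$.

Since $\int_I\zeta^s\,d\theta=\sin(\pi s)/s$, we have

$$\int_I(1+\zeta)(\gamma\zeta^{-\beta}-\bar\zeta)\,d\theta=\gamma\,\frac{\sin\pi a}{a\beta}-\pi=0 .$$

*This is where the exact value of $C$ is used.* We obtain $W=O(a)$ with

$$\mathcal TW=\gamma\zeta^{-\beta}-\bar\zeta,\qquad W(-\theta)=\overline{W(\theta)}.\tag{3}$$

Set

$$M=\bar\zeta-(1+\bar\zeta)W,\qquad V=\zeta^\beta M=1+O(a).$$

Differentiation and (3) give

$$\frac{M'}{2i}=\gamma\zeta^{-\beta}-W,\qquad \zeta^\beta+\bigl(1-a(1+\zeta)\bigr)V+\frac{1+\zeta}{2i}V'=\gamma(1+\zeta).\tag{4}$$

The number $\mu=\frac1{2\pi}\int_I(1+\zeta)M\,d\theta$ is real, by the symmetry in (3), and is $O(1)$. By its definition, there is $N=O(1)$ with

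$$\mathcal TN=M-2\mu\bar\zeta.\tag{5}$$

Finally, put

$$J=W+aN,\qquad B=\frac{M'}{2i}-\beta M-\bar\zeta\bar J .$$

**Lemma 3.** *There is a real-valued $\Lambda\in C^\infty(I)$ with $\Lambda=O(a)$ and $B=\mathcal T\Lambda-\bar\zeta\Lambda$.*

*Proof.* By (4),

$$B=\gamma\zeta^{-\beta}+aM-\bar\zeta+\bar\zeta(W-\bar J)=O(a).$$

Let $R=(1+\zeta)(\gamma\zeta^{-\beta}+aM)$ and

$$u=(1+\zeta)^2B=(1+\zeta)R-Q+QW-Q\bar J .$$

From (3)–(5),

$$\frac{R'}{2i}=\gamma\zeta^{-\beta}-a,\qquad\frac{Q'}{2i}=\bar\zeta-\zeta,$$

$$\frac{(QW)'}{2i}=1+\bar\zeta-\gamma(1+\zeta)\zeta^{-\beta},\qquad\frac{(Q\bar J)'}{2i}=\bar R-(1+2a\mu)(1+\zeta).$$

Therefore

$$\frac{u'}{2i}=-(\zeta R+\bar R)+(2-a+2a\mu)(1+\zeta).$$

The right side becomes real when multiplied by $e^{i\theta}$, so $\operatorname{Re}(e^{i\theta}u')=0$. With $b=\operatorname{Re}(e^{i\theta}u)$, this gives $e^{i\theta}u=b-ib'$.

Since $u$ vanishes to second order at the endpoints, $b$ vanishes to third order. Thus $\Lambda=-b/(4\cos^3\theta)$ is smooth, real and $O(a)$. Moreover,

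$$e^{i\theta}(1+\zeta)^2(\mathcal T\Lambda-\bar\zeta\Lambda)=i\cos\theta\,(Q\Lambda)'-e^{i\theta}Q\Lambda=b-ib'=e^{i\theta}u.\qquad\square$$

## 4. The weight

Fix a nonzero $F\in A^p(\mathbb H)$ and set

$$\lambda=\frac a{1+2a\mu}\in[a/2,2a].$$

Let $g_\lambda$ be the Green kernel of $\lambda-x^2\Delta$ with respect to hyperbolic area $dA/x^2$. It is positive, depends only on hyperbolic distance, decreases in $\lambda$, and has total integral $1/\lambda$. Define

$$\psi(z)=\lambda\int g_\lambda(z,w)\,|F(w)|^p\,\frac{dA(w)}{\operatorname{Re}w},$$

$$\sigma=\frac\psi x,\qquad t=\frac{|F|^p}\sigma,\qquad\delta=\lambda(t-1).$$

The function $x$ is harmonic, so the Green operator sends it to $x/\lambda$, by the mean value property. Fubini's theorem and the equation for $\psi$ give

$$\int\sigma=\int\sigma t=\int|F|^p,\qquad -x^2\Delta\psi=\delta\psi .\tag{6}$$

Since $|F|^p\in C^2$, we have $\psi\in C^3$.

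On the Euclidean disk $|w-z|<x/2$ we have $g_\lambda(z,w)\ge g_1(z,w)\gtrsim1$. Subharmonicity of $|F|^p$ then yields $\sigma\gtrsim a|F|^p$. Thus

$$t\lesssim1/a,\qquad-\lambda\le\delta\lesssim1,\qquad k:=t^a\le2.\tag{7}$$

Define

$$Z=-D\log\psi,\qquad\kappa=|Z|^2,\qquad n=\kappa-1+\delta,\qquad S=DZ+Z(1+Z).$$

For the model $\sigma=|F|^p=|z|^{-2}$, we have $Z=\bar z/z$ and $\kappa-1=\delta=S=0$.

Apply Harnack's inequality and interior $W^{2,4}$ estimates [4, Chapters 8–9] to (6), after translation and dilation. By (7), on every hyperbolic ball $\mathsf B$ of radius $1$ or $2$,

$$\sup_{\mathsf B}\sigma\lesssim\inf_{\mathsf B}\sigma,\qquad|Z|\le K_0,\qquad\int_{\mathsf B}\sigma x^2|\nabla Z|^2\lesssim\int_{\mathsf B}\sigma,\tag{8}$$

where $K_0\ge1$ is absolute. Also, $Z$ is uniformly Hölder continuous in the hyperbolic metric. In particular, $\|S\|_\sigma<\infty$.

Direct differentiation gives

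$$D\sigma=-(1+Z)\sigma,\qquad\bar DZ=1+Z+n,\qquad D\kappa=\bar ZS+Z\delta.\tag{9}$$

Using the commutator of $D$ and $\bar D$, we also get

$$\bar DS=(2+\bar Z)S+2Z(\kappa-1)+3Z\delta+D\delta .\tag{10}$$

**Lemma 4.** *We have*

$$\|(\kappa-1)_+\|_\sigma\lesssim\|\delta\|_\sigma,\qquad\|S\|_\sigma\lesssim\|\kappa-1\|_\sigma+\|\delta\|_\sigma .$$

*Proof.* Let $j$ be either the constant $1$ or the indicator of $\{\kappa>1\}$, and put $\phi=j(\kappa-1)$. By (9) and (10), the following hold up to errors $O\bigl(|\delta|(j|S|+|\delta|+|\phi|)\bigr)$:

$$\begin{aligned}
\sigma^{-1}(\bar D+1)(\sigma\phi\bar ZS)&=(j\kappa+\phi)|S|^2+\phi\bar Z(1-\bar Z)S+2\kappa\phi^2+\phi\bar ZD\delta,\\
\sigma^{-1}(D+1)(\sigma\phi\bar Z\delta)&=\phi\bar ZD\delta,\\
\sigma^{-1}(D+1)\bigl(\tfrac12\sigma\phi^2(1-\bar Z)\bigr)&=\phi\bar Z(1-\bar Z)S-\phi^2\operatorname{Re}Z .
\end{aligned}$$

Subtract the last two lines from the first. The divergence principle gives

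$$\int\sigma\Bigl[(j\kappa+\phi)|S|^2+(2\kappa+\operatorname{Re}Z)\phi^2\Bigr]\lesssim\int\sigma|\delta|\bigl(j|S|+|\delta|+|\phi|\bigr).$$

When $j$ is the indicator, the bracket is at least $j|S|^2+\phi^2$. The first estimate follows by Cauchy–Schwarz.

When $j=1$, we get

$$\int\sigma(2\kappa-1)|S|^2\lesssim\|\kappa-1\|_\sigma^2+\|\delta\|_\sigma^2+\|\delta\|_\sigma\|S\|_\sigma.$$

It remains to show that $\int_{\{\kappa<3/4\}}\sigma|S|^2\lesssim\|\kappa-1\|_\sigma^2$. Cover $\mathbb H$ by hyperbolic unit balls whose doubles have bounded overlap. If such a ball $\mathsf B$ meets $\{\kappa<3/4\}$, Hölder continuity gives $\kappa<7/8$ on a fixed proportion of $2\mathsf B$. By (8),

$$\int_{\mathsf B}\sigma|S|^2\lesssim\int_{\mathsf B}\sigma\lesssim\int_{2\mathsf B}\sigma(\kappa-1)^2 .$$

Summing over these balls finishes the proof. $\square$

## 5. The angle

In the model, $Z=e^{-2i\arg z}$. In general $-\frac12\arg Z$ has jumps, so we construct a substitute by solving an ordinary differential equation.

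**Lemma 5.** *There is $\theta\in W^{1,2}_{\rm loc}(\mathbb H)$ with values in $I$ such that, with $\zeta=e^{-2i\theta}$, the functions*

$$e_1=Z-\zeta,\qquad e_2=D\theta-\frac{1+\zeta}{2i}$$

*satisfy $\|e_1\|_\sigma+\|e_2\|_\sigma\lesssim\|\kappa-1\|_\sigma+\|\delta\|_\sigma$.*

*Proof.* Put $\omega=|S|+|\kappa-1|+|\delta|$. By Lemma 4, a bound by $\|\omega\|_\sigma$ suffices. From (9),

$$XZ=\tfrac12(1-Z^2)+O(\omega),\qquad YZ=\tfrac1{2i}(1+Z)^2+O(\omega).\tag{11}$$

Fix a smooth $\vartheta_0:\mathbb C\to I$ with $\vartheta_0(e^{-2is})=s$ whenever $s\in I$ and $\cos2s\ge-7/8$. Put $\vartheta=\vartheta_0(Z)$. On $\{\operatorname{Re}Z\ge-3/4\}$, the distance from $Z$ to this arc of the unit circle is $O(\omega)$. Hence on that set, by (11),

$$Z=e^{-2i\vartheta}+O(\omega),\quad X\vartheta=-\sin\vartheta\cos\vartheta+O(\omega),\quad Y\vartheta=\cos^2\vartheta+O(\omega).\tag{12}$$

Fix a function $\chi_0$ that vanishes on $(-\infty,-3/4]$, equals $K_0+2$ on $[-2/3,\infty)$, and has a smooth nondecreasing square root. Put $\chi=\chi_0(\operatorname{Re}Z)$.

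Since $\sigma\in L^1$, there is a sequence of numbers $x_0\to\infty$ along which

$$b(x_0):=x_0\int_{\mathbb R}\sigma(x_0,y)\,dy\to0.$$

For such an $x_0$, solve on $0<x\le x_0$ the equation

$$X\theta=-\sin\theta\cos\theta+\chi\,(\theta-\vartheta),\qquad\theta(x_0,y)=0 .$$

The right side is nonnegative at $\theta=\pi/2$ and nonpositive at $\theta=-\pi/2$. So $\theta$ stays in $I$ as $x$ decreases. Write $w=\theta-\vartheta$.

Let $LU=XU-(\operatorname{Re}Z)U$, so that $\partial_x(x\sigma U)=\sigma LU$. Suppose that $U\ge0$, that $U\lesssim1$ at $x=x_0$, and that $LU\ge\frac14U-Kf^2$. Integrating on horizontal lines, where the boundary term at small $x$ has the favorable sign, gives

$$\int_{x<x_0}\sigma U\lesssim\int_{x<x_0}\sigma f^2+b(x_0).\tag{13}$$

We apply this three times.

*First,* take $U_1=\chi e^{8\operatorname{Re}Z}w^2$. By (11), $X\operatorname{Re}Z=(\operatorname{Im}Z)^2+O(\omega)$. By (12), $wXw\ge(\chi-1)w^2-K\omega|w|$ on the support of $\chi$. Since $0\le\chi_0'\lesssim\sqrt{\chi_0}$,

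$$LU_1\ge\bigl(8(\operatorname{Im}Z)^2+2\chi-2-\operatorname{Re}Z\bigr)U_1-K\omega\sqrt{U_1}.$$

The coefficient of $U_1$ is at least $1$ if $\operatorname{Re}Z\ge-2/3$. If $-3/4\le\operatorname{Re}Z\le-2/3$, it is at least $1-8\omega$, because $(\operatorname{Im}Z)^2\ge7/16-\omega$. As $U_1$ is bounded, (13) applies with $f=\omega$. Put $\omega_1=\omega+\sqrt{U_1}$.

*Second,* take $U_2=|e_1|^2$. We have $Xe_1=-\frac12(Z+\zeta)e_1+O(\omega_1)$, so

$$LU_2=-(2\operatorname{Re}Z+\operatorname{Re}\zeta)U_2+O(\omega_1|e_1|).$$

The coefficient is at least $1/3$ where $\operatorname{Re}Z\le-2/3$. Elsewhere $|e_1|\lesssim\omega_1$, by (12). Thus (13) applies with $f=\omega_1$.

*Third,* take $U_3=u^2$, where $u=Y\theta-\cos^2\theta$. Differentiating the equation for $\theta$ and using $XY=YX+Y$ gives

$$\begin{aligned}Xu&=(2\sin^2\theta+\chi)u+\chi(\cos^2\theta-Y\vartheta)+wY\chi+\chi w\sin2\theta\\&=(2\sin^2\theta+\chi)u+O(\omega_1).\end{aligned}$$

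Since $2\chi-\operatorname{Re}Z\ge2/3$, (13) again applies with $f=\omega_1$.

Finally, $e_2=\chi w-iu$. We have proved

$$\int_{x<x_0}\sigma\bigl(|e_1|^2+|e_2|^2\bigr)\lesssim\|\omega\|_\sigma^2+b(x_0).$$

Let $x_0\to\infty$. A subsequence of the functions $\theta$ converges almost everywhere and weakly in $W^{1,2}_{\rm loc}$. Lower semicontinuity proves the lemma. $\square$

From now on, the functions of Section 3 are evaluated at this $\theta$.

## 6. Cancellation of the linear terms

Put

$$v=\sigma^\beta,\qquad\tau=v|F|^2=k\sigma,\qquad\mathbb E[u]=\int\tau u,\qquad\varepsilon=\frac{DF}F+a(1+Z).$$

The measure $\tau\,dA$ is finite, but we do not normalize it. The poles of $\varepsilon$ cause no difficulty, since $\varepsilon F$ is $C^2$. Cauchy's estimates and (8) show that $xF'$ and $x^2F''$ lie in $L^2(v)$.

We can therefore define the finite quantities

$$\mathcal E=\bigl(\mathbb E|\varepsilon|^2\bigr)^{1/2},\qquad\mathcal A=\|\kappa-1\|_\sigma+\|\delta\|_\sigma+\mathcal E,\qquad\mathcal B=a\mathcal A+\|\delta\|_\sigma+\mathcal E .$$

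**We write $\equiv$ for equality up to $O(\mathcal A\mathcal B)$.** Note that $\mathcal B\lesssim\mathcal A$. By (7) and Lemma 5, the functions $e_1,e_2,n,\varepsilon$ all have $L^2(\tau)$ norm $O(\mathcal A)$.

The definitions and (9) give

$$(\bar D+1)\tau=(\bar\varepsilon-\bar Z)\tau,\qquad(\bar D-1)\varepsilon=an,\qquad(\bar D-1)e_1=n+2i\zeta\bar e_2 .\tag{14}$$

Apply $\bar D+1$ to $\tau$, $\tau(1+Z)$ and $\tau\varepsilon$, and integrate. We find that

$$m:=\operatorname{Re}\mathbb E\varepsilon=\operatorname{Re}\mathbb EZ$$

and

$$m+\operatorname{Re}\mathbb E[\bar Z\varepsilon]=-\mathbb E\delta,\qquad m-\operatorname{Re}\mathbb E[\bar Z\varepsilon]=-a\,\mathbb En-\mathcal E^2.\tag{15}$$

**Lemma 6.** *Let*

$$\ell=-Wn-e_1\mathcal TW+M(\varepsilon-ae_1)+(M'-2i\beta M)e_2 .$$

*Then $\operatorname{Re}\mathbb E\ell\equiv-\beta\mu\,\mathbb E\delta$.*

*Proof.* For a smooth function $U$ of $\theta$, the product rule gives

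$$\tau^{-1}(\bar D+1)(\tau Uu)=U(\bar D-1)u+u\,\mathcal TU+u\bigl(U(\bar\varepsilon-\bar e_1)+U'\bar e_2\bigr).\tag{16}$$

We use this with $(U,u)=(W,e_1)$, $(N,\varepsilon-ae_1)$ and $(\Lambda,e_2)$. In each case the last term contributes $O(\mathcal A\mathcal B)$ to $\mathbb E$.

By (14) and the divergence principle, the first two choices give

$$\mathbb E[-Wn-e_1\mathcal TW]\equiv\mathbb E[2i\zeta W\bar e_2],\qquad\mathbb E[(\varepsilon-ae_1)\mathcal TN]\equiv\mathbb E[2ia\zeta N\bar e_2].\tag{17}$$

For the third choice, when $\theta$ is smooth we have $(\bar D-1)e_2=x^2\Delta\theta+\zeta\bar e_2$. Since $\Lambda$ is real, the second derivatives of $\theta$ disappear from the imaginary part of (16). By mollification, that imaginary part remains valid in distributions for our $\theta$. Lemma 3 now gives

$$\operatorname{Im}\mathbb E[Be_2]=\operatorname{Im}\mathbb E[e_2\mathcal T\Lambda+\Lambda\zeta\bar e_2]\equiv0.\tag{18}$$

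Next, (15) gives

$$2\operatorname{Re}\mathbb E[\bar\zeta\varepsilon]\equiv2\operatorname{Re}\mathbb E[\bar Z\varepsilon]\equiv a\,\mathbb E[\kappa-1]-\beta\,\mathbb E\delta.$$

Also $2\operatorname{Re}(\bar\zeta e_1)=\kappa-1-|e_1|^2$. Hence

$$2\operatorname{Re}\mathbb E[\bar\zeta(\varepsilon-ae_1)]\equiv-\beta\,\mathbb E\delta.\tag{19}$$

In the term $M(\varepsilon-ae_1)$ of $\ell$, write $M=\mathcal TN+2\mu\bar\zeta$. By (17) and (19),

$$\operatorname{Re}\mathbb E\ell\equiv\operatorname{Re}\mathbb E\bigl[2i\zeta J\bar e_2+(M'-2i\beta M)e_2\bigr]-\beta\mu\,\mathbb E\delta=\operatorname{Re}\mathbb E[2iBe_2]-\beta\mu\,\mathbb E\delta .$$

Now apply (18). $\square$

## 7. The holomorphic test function

For $w=v$ or $w=1/v$, let $\mathcal H_w$ be the Hilbert space of $W^{1,2}_{\rm loc}$ functions with

$$\|u\|_{\mathcal H_w}^2=\|u\|_w^2+\|x\nabla u\|_w^2<\infty.$$

The cutoffs of Section 2 show that $C_c^\infty$ is dense. By (8), multiplication by $v$ is an isomorphism $\mathcal H_v\to\mathcal H_{1/v}$ with absolute bounds. For $\xi\in\mathcal H_{1/v}$ and $\eta\in\mathcal H_v$,

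$$\langle(D+1)\xi,\eta\rangle=-\langle\xi,\bar D\eta\rangle,\qquad\langle\bar D\xi,\eta\rangle=-\langle\xi,(D+1)\eta\rangle.\tag{20}$$

The space $\mathcal H_v$ contains $F$, $DF$, and the product of $F$ with any smooth function of $(Z,\theta)$.

**Lemma 7.** *For $\phi\in\mathcal H_v$,*

$$\operatorname{Re}\langle(D+2)(v\phi),(D+1)\phi\rangle\gtrsim\|\phi\|_{\mathcal H_v}^2 .$$

*Proof.* We may take $\phi\in C_c^\infty$. Put $w=xv$ and $u=x^{1/2}\phi$. Since $\bar D(D+2)=x^2\Delta+3X+iY$, the left side equals

$$\operatorname{Re}\int\bar u\Bigl(-\Delta+\frac3{4x^2}-\frac ix\partial_y\Bigr)(wu)=\int\Bigl[w|\nabla u|^2+\Bigl(\frac{3w}{4x^2}-\frac{\Delta w}2\Bigr)|u|^2+\frac wx\operatorname{Im}(\bar u\,\partial_yu)\Bigr].$$

As $w=x^a\psi^\beta$, we have

$$\frac{\Delta w}w=\beta\frac{\Delta\psi}\psi-a\beta|\nabla\log\sigma|^2\le\frac\lambda{x^2}.$$

So the integral is at least

$$\int w\Bigl[\tfrac12|\nabla u|^2+\bigl(\tfrac14-\tfrac\lambda2\bigr)\frac{|u|^2}{x^2}\Bigr]\gtrsim\|\phi\|_{\mathcal H_v}^2.\qquad\square$$

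Put $h=vF$ and $G_0=hZ\zeta^{-a}$. In the model, $G_0=z^{-2/q}$. The next lemma corrects $G_0$ to a holomorphic function.

**Lemma 8.** *There is a holomorphic $G$ with $\|G-G_0\|_{1/v}\lesssim\mathcal B$ and*

$$2C\operatorname{Re}\langle G,F\rangle-\|G\|_{1/v}^2\equiv\mathbb E[a+\beta t]+\frac{\mathcal E^2}a.\tag{21}$$

*Proof.* **Construction.** Let

$$H=-(D+1)h=h(Z-\varepsilon),\qquad H_1=H+(D+2)(h\overline W).$$

By (3) and (9),

$$H_1-\gamma G_0=h\Bigl[e_1\bigl(1-\overline W-\gamma\zeta^{-a}\bigr)-\varepsilon\bigl(1-\overline W\bigr)+e_2\overline W'\Bigr],$$

$$\bar DG_0=h\zeta^{-a}\bigl[\delta+aZ(\bar e_1+2i\bar e_2)\bigr].$$

Both have $L^2(1/v)$ norm $O(\mathcal B)$. By (20), the functional $\eta\mapsto\langle H_1,(D+1)\eta\rangle$ therefore has norm $O(\mathcal B)$ on $\mathcal H_v$.

Lemma 7 and the Lax–Milgram theorem give $\phi$ with $\|\phi\|_{\mathcal H_v}\lesssim\mathcal B$ such that the function $G$ defined by

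$$\gamma G=H_1+(D+2)(v\phi)=H+(D+2)\xi,\qquad\xi=h\overline W+v\phi,$$

satisfies

$$\langle G,(D+1)\eta\rangle=0\qquad(\eta\in\mathcal H_v).\tag{22}$$

By Weyl's lemma, $G$ is holomorphic. The bounds above give $\|G-G_0\|_{1/v}\lesssim\mathcal B$.

**The pairing with $F$.** By (20), $\langle(D+2)\xi,\eta\rangle=\langle\xi,(1-\bar D)\eta\rangle$. Also $\bar DDF=DF$. Using (22) with $\eta=F$, we get

$$\gamma\langle G,F\rangle=-\gamma\langle G,DF\rangle=-\langle H,DF\rangle=-\langle h,DF\rangle.$$

The real part of the right side is $a\,\mathbb E1-\beta m$. Hence

$$2C\operatorname{Re}\langle G,F\rangle=2\,\mathbb E1-\frac{2\beta}a\,m.\tag{23}$$

**The norm of $G$.** Since $(1-\bar D)\bigl((1+Z)F\bigr)=-nF$, we have

$$\gamma\langle G,(1+Z)F\rangle=\mathbb E[(Z-\varepsilon)(1+\bar Z)]-\langle\xi,nF\rangle .$$

By (15) and the bound for $\phi$,

$$\gamma\operatorname{Re}\langle G,(1+Z)F\rangle\equiv\mathbb E\kappa+m+\mathbb E\delta-\operatorname{Re}\mathbb E[Wn].\tag{24}$$

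The second identity in (4) gives

$$\frac{G_0}v+(D+1)(FV)=\gamma(1+Z)F+rF,\tag{25}$$

where

$$r=e_1(\zeta^{-a}-\gamma)+V(\varepsilon-ae_1)+V'e_2 .$$

We have $\|rF\|_v\lesssim\mathcal B$, $\|G-h\zeta^\beta\|_{1/v}\lesssim\mathcal A$ and $\zeta^{-\beta}r=\ell+Wn$. Consequently

$$\operatorname{Re}\langle G,rF\rangle\equiv\operatorname{Re}\mathbb E[\ell+Wn].$$

Pair $G$ with (25), and use (22), (24) and Lemma 6. This gives

$$\operatorname{Re}\langle G,G_0/v\rangle\equiv\mathbb E\kappa+m+(1-\beta\mu)\,\mathbb E\delta .$$

Since $\|G_0\|_{1/v}^2=\mathbb E\kappa$ and $\|G-G_0\|_{1/v}^2\equiv0$, it follows that

$$\|G\|_{1/v}^2\equiv\mathbb E\kappa+2m+2(1-\beta\mu)\,\mathbb E\delta.\tag{26}$$

Subtract (26) from (23). The coefficient of $m$ is $-2/a$, and (15) gives $-2m=\mathbb E\delta+a\,\mathbb En+\mathcal E^2$. The terms $\mathbb E\kappa$ cancel, leaving

$$2C\operatorname{Re}\langle G,F\rangle-\|G\|_{1/v}^2\equiv\mathbb E1+\beta\Bigl(\frac1a+2\mu\Bigr)\mathbb E\delta+\frac{\mathcal E^2}a .$$

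By the choice of $\lambda$, we have $(1/a+2\mu)\delta=t-1$. This proves (21). $\square$

## 8. Proof of Proposition 2

Let $G$ be as in Lemma 8. Put $g=|G|\sigma^{-1/q}$, so that $|G|^2/v=\sigma g^2$.

The arithmetic–geometric mean inequality with weights $aq/2$ and $\beta q$ gives

$$\tfrac2qg^q\le ag^2+2\beta g=g^2+\beta-\beta(g-1)^2.\tag{27}$$

In particular, $G\in A^q$. With weights $a$ and $\beta$, it gives

$$\Psi(t):=t^a(a+\beta t)-t=t^a\bigl(a+\beta t-t^\beta\bigr)\ge0.$$

Combining (21), (27) and (6), we obtain

$$2C\operatorname{Re}\langle G,F\rangle-\frac2q\int|G|^q-\frac2p\int|F|^p\ \ge\ \mathcal R^2-K\mathcal A\mathcal B,\tag{28}$$

where

$$\mathcal R^2=\int\sigma\Psi(t)+\frac{\mathcal E^2}a+\beta\|g-1\|_\sigma^2 .$$

It remains to absorb the error. Put

$$\mathcal G=\|1-\sqrt{k\kappa}\|_\sigma,\qquad\nu=\bigl(\log(1/a)\bigr)^{-1/2}.$$

We need three estimates.

First, $|G_0|\sigma^{-1/q}=\sqrt{k\kappa}$. So Lemma 8 gives

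$$\mathcal G\lesssim\mathcal R+\mathcal B.\tag{29}$$

Second, $(\sqrt k-1)_+\le a(t-1)_+\lesssim|\delta|$, and

$$(1-\kappa)_+\le2|1-\sqrt{k\kappa}|+2(\sqrt k-1)_+.$$

Together with the first estimate of Lemma 4, this gives

$$\|\kappa-1\|_\sigma\lesssim\mathcal G+\|\delta\|_\sigma.\tag{30}$$

Third, consider $a+\beta t-t^\beta$. It vanishes with its first derivative at $t=1$. For $0<t\le K/a$, its second derivative $a\beta t^{-1-a}$ is at least $a/(4t)$. Therefore, by (7),

$$\Psi(t)\ge\frac{ka}4(t\log t-t+1)\gtrsim ka\,(t-1)^2\,\frac{\log(e+t)}{e+t}\gtrsim k\,\delta^2\log(1/a).$$

This controls $\delta$ where $k\ge1/(4K_0^2)$. On the remaining set, $t<1$, so $|\delta|\le\lambda$, while $1-\sqrt{k\kappa}\ge1/2$. Hence

$$\|\delta\|_\sigma\lesssim\nu\mathcal R+a\mathcal G.\tag{31}$$

We also have $\mathcal E\le\sqrt a\,\mathcal R$. Thus (30) and (31) imply

$$\mathcal A\lesssim\mathcal G+\mathcal R,\qquad\mathcal B\lesssim a\mathcal G+\nu\mathcal R .$$

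For small $a$, (29) now gives $\mathcal G\lesssim\mathcal R$. It follows that

$$\mathcal A\mathcal B\lesssim\nu\mathcal R^2.$$

The implied constant is absolute and $\nu\to0$ as $a\to0$. So for all $a$ below an absolute threshold, the right side of (28) is at least $\mathcal R^2/2$.

Finally, $\mathcal R>0$. Otherwise $\mathcal A=0$, so $\delta=0$ and $x\sigma$ is a positive harmonic function. The Herglotz representation would then give $\sigma\ge c|1+z|^{-2}$ for some $c>0$, contradicting $\sigma\in L^1$. This proves Proposition 2, and hence (2). $\square$

## 9. From the half-plane to the disk

Keep $p$ large. By (2) and duality,

$$C_{\mathbb H}:=\|P_{\mathbb H}\|_{L^q\to L^q}\le C.$$

For $g\in L^q(\mathbb D)$, put $g_j=\frac1\pi\int_{\mathbb D}g(w)\bar w^j\,dA(w)$. Then $P_{\mathbb D}g(w)=\sum_{j\ge0}(j+1)g_jw^j$. Define

$$\widetilde G(z)=\sum_{j\ge0}(j+a)g_je^{-(j+a)z},\qquad\phi(x)=\Bigl(\int_0^{2\pi}|\widetilde G(x+iy)|^q\,dy\Bigr)^{1/q}.$$

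**Step 1: transference.** We claim that

$$\int_0^\infty\phi^q\,dx\le C_{\mathbb H}^q\,\|g\|_{L^q}^q.\tag{32}$$

By Fatou's lemma, it suffices to treat $g\in C_c^\infty(\mathbb D\setminus\{0\})$. Set $\tilde g(z)=g(e^{-z})e^{-2x+a\bar z}$. Then $|\tilde g|^q$ is $2\pi$-periodic in $y$, and its integral over a period strip is $\|g\|_{L^q}^q$.

Poisson summation gives

$$\sum_{l\in\mathbb Z}\frac{e^{-2\pi ial}}{(u-2\pi il)^2}=\sum_{j\ge0}(j+a)e^{-(j+a)u}\qquad(\operatorname{Re}u>0).$$

Hence the absolutely convergent integral $P_{\mathbb H}\tilde g$ equals $\widetilde G$.

Fix $x_0>0$, and apply the bound $C_{\mathbb H}$ to $\tilde g\,1_{\{|y|<T\}}$. On the rectangle $0<x<x_0$, $|y|<T$, its projection differs from $\widetilde G$ by at most $K_g/(1+T-|y|)$. The $L^q$ norm of this error over the rectangle is bounded in $T$. Divide by $T^{1/q}$, let $T\to\infty$, and then let $x_0\to\infty$. This proves (32).

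**Step 2: a Hardy inequality.** In this step, integrals are over $0<x<\infty$. Comparing coefficients gives

$$e^{-az}P_{\mathbb D}g(e^{-z})=\widetilde G(z)+\beta\int_0^\infty\widetilde G(z+u)\,du .$$

Put $\Phi(x)=\int_x^\infty\phi$ and $s=1-e^{-(4-2q)x}$. Since $2-aq=4-2q$, Minkowski's inequality yields

$$\|P_{\mathbb D}g\|_{L^q}^q\le\int(1-s)(\phi+\Phi)^q.$$

By convexity and concavity respectively,

$$(\phi+\Phi)^q\le(1-s)^{1-q}\phi^q+s^{1-q}\Phi^q,\qquad(1-s)^{2-q}\le1-(2-q)s.$$

Therefore

$$\|P_{\mathbb D}g\|_{L^q}^q\le\int\phi^q-(2-q)I_1+I_2,\tag{33}$$

where

$$I_1=\int s\phi^q,\qquad I_2=\int(1-s)s^{1-q}\Phi^q.$$

Integral means of holomorphic functions increase with the radius, so $e^{ax}\phi(x)$ is nonincreasing. Thus $\Phi\le\phi/a$. Also $\Phi$ is bounded, so $I_2<\infty$. Integration by parts and Hölder's inequality give

$$I_2=\frac q{2(2-q)^2}\int s^{2-q}\phi\,\Phi^{q-1}\le\frac q{2(2-q)^2}\,I_1^{1/q}\Bigl(\int s^{1-q}\Phi^q\Bigr)^{1/p}.$$

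Since $s^{1-q}\le2(1-s)s^{1-q}+4s$, the last integral is at most $2I_2+4a^{-q}I_1$.

If $I_2>\frac23I_1$, we would therefore have

$$1\le\frac q{2(2-q)^2}\Bigl(\frac32\Bigr)^{1/q}\bigl(2+6a^{-q}\bigr)^{1/p}.$$

The right side tends to $3/4$ as $p\to\infty$. So for large $p$ we have $I_2\le\frac23I_1$, and also $2-q\ge\frac34$. Then (32) and (33) give

$$\|P_{\mathbb D}g\|_{L^q}^q\le C_{\mathbb H}^q\,\|g\|_{L^q}^q-\tfrac1{12}I_1.\tag{34}$$

**Proof of Theorem 1.** For all sufficiently large $p$, Liu's lower bound (1), together with (34) and (2), gives

$$C\le\|P_{\mathbb D}\|_{L^q\to L^q}\le C_{\mathbb H}\le C.$$

So equality holds throughout. By duality, the same values hold on $L^p$.

The norm of $P_{\mathbb H}$ on $L^p$ is not attained, by (2). The norm of $P_{\mathbb D}$ on $L^q$ is not attained, by (34), because $I_1>0$ unless $P_{\mathbb D}g=0$. An operator on a reflexive space attains its norm exactly when its adjoint does, which covers the conjugate exponents. $\square$

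## References

1. A. Agazzi, K. Astala, R. Bañuelos et al., *Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling–Ahlfors transform*, arXiv:2609.28311.
2. M. Dostanić, *Two sided norm estimate of the Bergman projection on $L^p$ spaces*, Czechoslovak Math. J. 58 (2008), 569–575.
3. M. Dostanić and K. Zhu, *Integral operators induced by the Fock kernel*, Integral Equations Operator Theory 60 (2008).
4. D. Gilbarg and N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
5. W. Gryc and T. Kemp, *Duality in Segal–Bargmann spaces*, J. Funct. Anal. 261 (2011); arXiv:1211.6061.
6. H. Hedenmalm, *Bloch functions and asymptotic tail variance*, Adv. Math. 313 (2017); arXiv:1509.06630.
7. B. Hollenbeck and I. Verbitsky, *Best constants for the Riesz projection*, J. Funct. Anal. 175 (2000), 370–392.
8. C. Liu, *Sharp Forelli–Rudin estimates and the norm of the Bergman projection*, J. Funct. Anal. 268 (2015), 255–277.
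9. C. Liu, A. Perälä and L. Zhou, *Two-sided norm estimates for Bergman-type projections with an asymptotically sharp lower bound*, Rev. Mat. Iberoam. 34 (2018), 1427–1441.
10. K. Zhu, *A sharp norm estimate of the Bergman projection on $L^p$ spaces*, Contemp. Math. 404 (2006).
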